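\documentclass[12pt]{amsart}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem*{roundthm}{Theorem \ref{T:round}}
\newtheorem*{bisectthm}{Theorem \ref{T:bisect}}
\newtheorem*{genusthm}{Theorem \ref{T:genus}}
\newtheorem*{gapthm}{Theorem \ref{T:gap}}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\theoremstyle{remark}
\newtheorem{Rem}{Remark}
\numberwithin{equation}{section}
\newcommand{\bd}{\partial}
\newcommand{\E}{\mathbb E}
\newcommand{\sgn}{\operatorname{sgn}}

\begin{document}
\title{Extremal Cheeger constants and isoperimetric profiles of surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the round sphere is the unique maximizer, among
riemannian 2-spheres of given area, of the Cheeger constant normalized
by the mean. This is an $L^1$ analogue of Hersch's theorem. For the
usual Cheeger constant $h$ we obtain the same result when the conformal
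factor is pinched, and up to a factor $1.061$ in general.

We show that every surface of genus $g$ and area $A$ satisfies
$h^2A\leq(\pi/2+o(1))g$. For hyperbolic surfaces this gives
$h\leq 1/\sqrt8+o(1)$, where the previous bound was $2/\pi$. Finally we
find the optimal threshold, $2\sqrt{\pi t}$, in the gap theorem for
isoperimetric profiles of surfaces of finite genus.
\end{abstract}
\maketitle

\section{Introduction}

Let $S$ be a closed orientable surface with a smooth riemannian metric.
We write $A$ for area and $l$ for length. The difficulty of cutting $S$
in two is measured by either of the constants
$$h(S)=\inf_\Omega\frac{l(\bd\Omega)}{\min\{A(\Omega),A(S-\Omega)\}},
\qquad
k(S)=\inf_\Omega\frac{l(\bd\Omega)\,A(S)}{2A(\Omega)A(S-\Omega)}.$$
Here and below regions have piecewise smooth boundary and need not be
connected. The first is Cheeger's constant. By the co-area formula, $h$
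and $k$ are the best constants in the inequalities
\begin{equation}\label{E:poincare}
h\int_S|u-\operatorname{median}(u)|\leq\int_S|\nabla u|,\qquad
k\int_S|u-\operatorname{mean}(u)|\leq\int_S|\nabla u|
\end{equation}
for Lipschitz functions $u$. One has $k\leq h\leq 2k$, and $h=k=1$ for
the unit sphere.

Papasoglu \cite{Pa} proved that $h\sqrt{A(S)}$ is at most $16$ for
spheres and at most $4000g^2$ in genus $g\geq1$. Balacheff and Sabourau
\cite{BS} observed that Cheeger's inequality $h^2\leq4\lambda_1$,
combined with the eigenvalue estimates of Hersch \cite{He} and Yang--Yau
\cite{YY}, gives the right dependence on the genus. In this way one gets
$$h(S)^2A(S)\leq32\pi\,d(g),\qquad d(g)=\Big[\frac{g+3}2\Big].$$
For related results on cutting spheres see \cite{Al}, \cite{Li}. None of
these arguments identifies the surfaces that are hardest to cut. Our
first theorem does so in genus zero.

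\begin{roundthm}
Let $S$ be a closed orientable riemannian surface of genus $g$. Then
$$k(S)^2A(S)\leq4\pi\,d(g),\qquad h(S)^2A(S)<\tfrac92\pi\,d(g).$$
Equality holds in the first inequality if and only if $S$ is a round
sphere.
\end{roundthm}

So the supremum of $h^2A$ over spheres lies between $4\pi$ and $9\pi/2$.
We conjecture that it is $4\pi$, and more strongly that every sphere can
be bisected by a curve of length at most $\sqrt{\pi A}$. This would
extend Pu's inequality \cite{Pu}. It is the counterpart for spheres of
P\'olya's problem on bisecting convex plane domains, solved in
\cite{EFKNT}. We do not prove the conjecture in full, but we prove it
for an explicit open set of metrics. Recall that every riemannian sphere
can be written as $(\mathbb S^2,\rho^2ds_0^2)$, with $ds_0^2$ the round
metric and $\int x\rho^2=0$.

\begin{bisectthm}
Let $S=(\mathbb S^2,\rho^2ds_0^2)$, where $\int x\rho^2=0$ and
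$\max\rho^2\leq2\min\rho^2$. If $\rho$ is not constant then some circle
of length less than $\sqrt{\pi A(S)}$ divides $S$ into two discs of
equal area. In particular $h(S)^2A(S)<4\pi$.
\end{bisectthm}

No derivative of $\rho$ is controlled here. The analogous inequality for
closed geodesics is known under a pinching of the curvature \cite{ABHS}.

We turn to large genus. The eigenvalue bound of Ros \cite{Ro} gives
$h^2A\leq(38.4+o(1))g$. For hyperbolic surfaces Budzinski, Curien and
Petri \cite{BCP} proved that $h\leq2/\pi+o(1)$, using Poisson--Voronoi
tessellations. They point out that the decompositions postulated by
Brooks and \.Zuk \cite{BZ} would give $1/2$. We go below this value,
without any assumption on the curvature.

\begin{genusthm}
There is a constant $C$ such that every closed orientable riemannian
surface of genus $g\geq2$ satisfies
$$h(S)^2A(S)\leq\frac\pi2\Big(1+\frac C{\log^2g}\Big)g.$$
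In particular hyperbolic surfaces satisfy $h(S)\leq1/\sqrt8+o(1)$ as
$g\to\infty$.
\end{genusthm}

We also show that there are hyperbolic surfaces with $h\geq0.21$ in
every large genus (Proposition \ref{P:lower}), while
$1/\sqrt8=0.353\ldots$ So the asymptotically best constant in
$h\leq c\sqrt{g/A}$ is known up to a factor $1.7$. We do not find its
exact value.

The isoperimetric profile $I_S(t)$ of a surface of infinite area is the
infimum of $l(\bd\Omega)$ over compact regions of area $t$. Papasoglu
used his Cheeger estimate to prove a gap theorem in finite genus: if
$I_S(t)\geq100\sqrt t$ on an interval $[K,100K]$ then $I_S$ grows at
least linearly. For simply connected surfaces the correct threshold is
$2\sqrt{\pi t}$, by Wenger's optimal form \cite{We} of Gromov's theorem
on subquadratic filling area. We show that this threshold holds in
finite genus, with any number of holes, and that a bounded range of
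areas suffices.

\begin{gapthm}
For every $\beta>4\pi$ there is $\Lambda$ with the following property.
Let $S$ be an orientable riemannian surface without boundary, of finite
genus and infinite area, not necessarily complete. Assume that for some
$K>0$ we have $I_S(t)^2\geq\beta t$ for all $t\in[K,\Lambda K]$. Then
$\liminf_{t\to\infty}I_S(t)/t>0$.
\end{gapthm}

The euclidean plane shows that one cannot take $\beta=4\pi$.

\subsection{Outline of the proofs}

All four proofs cut the surface along curves supplied by its conformal
structure. For Theorem \ref{T:round} we put the center of mass at the
origin, as Hersch did, and cut along a random great circle. Such cuts
go back to \cite{Pu}, and were used for graph separators in \cite{MTTV}.
A great circle need not bisect the area. However, a non-constant
conformal factor also shortens the average great circle, and we show
that this gain is larger than the loss.

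For Theorem \ref{T:bisect} we move each great circle parallel to itself
until it bisects the area. Any two of the resulting circles meet exactly
twice. This controls the density with which they cover the sphere.

For Theorem \ref{T:genus} we cut along the zero set of a Gaussian random
function whose frequency is close to the bottom of the spectrum of the
hyperbolic plane. Gaussian waves were used in a similar way for regular
graphs of large girth in \cite{CGHV}, \cite{Ly}. The radial test
functions are in the spirit of Cheng \cite{Ch}, and we deal with
concentration of area in the manner of Korevaar \cite{Ko}.

For Theorem \ref{T:gap} we embed a region with small boundary
conformally in the plane. The hypothesis forces the area of euclidean
discs to grow like $r^\gamma$ with $\gamma>2$. This is impossible over
a long range of scales.

\section{Cheeger constants and the round sphere}

Let $\sigma$ be the invariant probability measure on the unit sphere
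$\mathbb S^2\subset\mathbb R^3$. All norms in this section refer to
$\sigma$. We consider the symmetric operator
$$Tf(v)=\int\big(\sgn(v\cdot x)-\sqrt2\,v\cdot x\big)f(x)\,d\sigma(x).$$
The function $Tf$ is always odd, and $T1=0$.

\begin{Lem}\label{L:T}
We have
$$\|Tf\|_2\leq\tfrac18\|f\|_2,\qquad\|Tf\|_2^2\leq0.253\,\|f\|_1^2,
\qquad\|Tf\|_\infty\leq(\sqrt2-1)\|f\|_\infty.$$
\end{Lem}
\begin{proof}
By the Funk--Hecke formula $T$ vanishes on spherical harmonics of even
degree, and multiplies those of odd degree $n$ by
$\int_0^1(1-\sqrt2t)P_n(t)\,dt$, where $P_n$ is the Legendre polynomial.
For $n=1$ this is $\frac12-\frac{\sqrt2}3\in(0,\frac18)$. For $n\geq3$
it is $P_{n-1}(0)/(n+1)$, and $|P_{n-1}(0)|\leq\frac12$. This proves
the first inequality.

Since $v\cdot x$ is uniformly distributed on $[-1,1]$, the other two
follow from
$$\int_0^1(1-\sqrt2t)^2dt=\tfrac53-\sqrt2<0.253,\qquad
\int_0^1|1-\sqrt2t|\,dt=\sqrt2-1.\qedhere$$
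\end{proof}

\begin{Lem}\label{L:balance}
Let $\rho\geq0$ satisfy $\int\rho^2d\sigma=1$ and
$\int x\rho^2d\sigma=0$. Set
$$m=\int\rho\,d\sigma,\qquad y(v)=\int\sgn(v\cdot x)\rho(x)^2d\sigma(x),
\qquad H=\sqrt{9/8}.$$
Then $\|y\|_2^2\leq\frac23(1-m)$ and $m<H(1-\|y\|_1)$.
\end{Lem}
\begin{proof}
The center of mass condition gives $y=T(\rho^2)$. Write $\rho=m+\eta$
and $s=\|\eta\|_2$, so that $m^2+s^2=1$. Then $y=2mT\eta+T(\eta^2)$. By
Lemma \ref{L:T} and the Cauchy--Schwarz inequality,
$$\|y\|_2^2\leq s^2\big(\tfrac14m+\sqrt{0.253}\,s\big)^2
\leq\big(\tfrac1{16}+0.253\big)s^2\leq\tfrac13(1-m^2)\leq\tfrac23(1-m).$$

For the second inequality let $\psi=T(\sgn y)$. Then
$\|y\|_1=\int\rho^2\psi\,d\sigma$, the function $\psi$ is odd,
$|\psi|\leq\sqrt2-1$ and $\|\psi\|_2\leq\frac18$. Let $b=0.61$. Since
$b>H|\psi|$, we have pointwise
$$\rho+H\psi\rho^2\leq b\rho^2+\frac1{4(b-H\psi)}.$$
We integrate, averaging the last term over $x$ and $-x$. This gives
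\begin{align*}
m+H\|y\|_1&\leq b+\frac1{4b}\Big(1+\int\frac{H^2\psi^2}{b^2-H^2\psi^2}
\,d\sigma\Big)\\
&\leq b+\frac1{4b}\Big(1+\frac{9/512}{b^2-\frac98(\sqrt2-1)^2}\Big)
<1.0602,
\end{align*}
while $H>1.0606$.
\end{proof}

\begin{Thm}\label{T:round}
Let $S$ be a closed orientable riemannian surface of genus $g$. Then
$$k(S)^2A(S)\leq4\pi\,d(g),\qquad h(S)^2A(S)<\tfrac92\pi\,d(g).$$
Equality holds in the first inequality if and only if $S$ is a round
sphere.
\end{Thm}
\begin{proof}
Write $A=A(S)$. There is a non-constant holomorphic map
$\phi:S\to\mathbb S^2$ of degree $d\leq d(g)$ (see \cite{GH}, ch.~2).
By Hersch's lemma \cite{He}, every non-atomic probability measure on
$\mathbb S^2$ has an image under a M\"obius map with center of mass $0$.
So we may assume that $\int_S\phi\,dA=0$.

Let $j$ be the factor by which $\phi$ stretches lengths. The image under
$\phi$ of the normalized area of $S$ is $\rho^2\sigma$, where
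$$\rho(x)^2=\frac{4\pi}A\sum_{p\in\phi^{-1}(x)}j(p)^{-2}.$$
Thus Lemma \ref{L:balance} applies to $\rho$.

For $v\in\mathbb S^2$ let $\Omega_v=\{p\in S:\phi(p)\cdot v\geq0\}$. Its
area is $A(1+y(v))/2$, and its boundary is smooth for almost every $v$.
Put $L=\sqrt{\pi dA}$. Averaging over great circles and applying the
Cauchy--Schwarz inequality in each fibre, we get
\begin{equation}\label{E:avg}
\int l(\bd\Omega_v)\,d\sigma(v)
=2\pi\int\sum_{p\in\phi^{-1}(x)}j(p)^{-1}d\sigma(x)\leq Lm.
\end{equation}
On the other hand, by the definitions of $k$ and $h$,
$$l(\bd\Omega_v)\geq\tfrac12kA\,(1-y(v)^2),\qquad
l(\bd\Omega_v)\geq\tfrac12hA\,(1-|y(v)|).$$
Integrating these and using Lemma \ref{L:balance} we obtain
\begin{equation}\label{E:stab}
\frac{kA}{2L}\leq\frac{3m}{1+2m}\leq1,\qquad \frac{hA}{2L}<H.
\end{equation}
Since $(2L)^2/A=4\pi d$, both inequalities follow.

Suppose that $k^2A=4\pi d(g)$. Then $m=1$, so $\rho=1$ almost
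everywhere, and equality holds in \eqref{E:avg}. Hence $j^2=4\pi d/A$
almost everywhere, and by continuity everywhere. So $\phi$ is an
unbranched covering of the sphere and a local homothety. It follows that
$S$ is a round sphere. Conversely, on the unit sphere the isoperimetric
inequality $l(\bd\Omega)^2\geq A(\Omega)(4\pi-A(\Omega))$ gives $k=1$.
\end{proof}

\begin{Rem}
Since $\|\rho-1\|_2^2=2(1-m)$, inequality \eqref{E:stab} also gives
stability. A sphere of area $4\pi$, written in Hersch's normalization,
satisfies $\|\rho-1\|_2^2\leq6(1-k)$.
\end{Rem}

\section{Bisecting a sphere}

In this section $S=(\mathbb S^2,\rho^2ds_0^2)$, with $\rho$ smooth and
positive and $\int\rho^2d\sigma=1$. So $A(S)=4\pi$.

For each $v\in\mathbb S^2$ there is a unique
$\alpha(v)\in(-\frac\pi2,\frac\pi2)$ such that the cap
$\{x:x\cdot v\geq\sin\alpha(v)\}$ contains half of the area of $S$. The
function $\alpha$ is odd, and it is smooth by the implicit function
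theorem. The boundary $\gamma_v$ of the cap consists of the points
$$x=v\sin\alpha+\theta\cos\alpha,$$
where $\theta$ is a unit tangent vector at $v$. We write
$\langle\cdot\rangle$ for the average over $\theta$, and $\E$ for the
average over $v$. We set
$$b=\nabla\alpha,\qquad\epsilon=\E|b|^2.$$

When $v$ moves with velocity $e$, the circle $\gamma_v$ moves with
normal velocity $(\theta-b)\cdot e$ in the round metric. Since the area
of the cap does not change,
\begin{equation}\label{E:bary}
\langle\rho^2(\theta-b)\rangle=0.
\end{equation}
In particular $|b|<1$.

Let $U$ be the unit tangent bundle of the round sphere, with its
invariant probability measure. Define $\Pi:U\to U$ by following the
geodesic flow from $(v,\theta)$ for time $\frac\pi2-\alpha(v)$. Then
$\Pi(v,\theta)=(x,n)$, where $n$ is the outer normal of the cap at $x$.
The map $\Pi$ preserves each orbit of the flow, and its derivative along
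the orbit is $1-b\cdot\theta>0$. So $\Pi$ is a diffeomorphism, and for
every bounded function $F$ on $U$,
\begin{equation}\label{E:jac}
\int_UF=\E\langle(1-b\cdot\theta)\,F\circ\Pi\rangle.
\end{equation}

We define a function $f$ on $U$ and a weight $\omega$ on $\mathbb S^2$ by
$$f(\Pi(v,\theta))=\frac{1-|b|^2}{1-b\cdot\theta},\qquad
\omega(v)=\frac{1-|b|^2}{\cos\alpha}.$$
Let $W=\E\,\omega$, and let $D(x)$ be the average of $f(x,n)$ over $n$.
By \eqref{E:jac},
\begin{equation}\label{E:dens}
\E\Big(\omega\int_{\gamma_v}F(x,n)\,ds_0\Big)=2\pi\int_UFf.
\end{equation}
So $D$ is the density with which the weighted circles cover the sphere.
From \eqref{E:jac} and \eqref{E:bary} we also get
\begin{equation}\label{E:mom}
\int D\,d\sigma=1-\epsilon,\qquad\int\rho^2D\,d\sigma=1,\qquad
\int_Uf^2=\E(1-|b|^2)^{3/2}.
\end{equation}
For the second identity, note that $\int\rho^2D\,d\sigma$ and
$\int\rho^2d\sigma$ are both equal to
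$\E\big((1-|b|^2)\langle\rho^2\rangle\big)$. For the third we used
$\langle(1-b\cdot\theta)^{-1}\rangle=(1-|b|^2)^{-1/2}$.

\begin{Lem}\label{L:cross}
We have $\int D^2d\sigma\leq\frac34W^2+\frac14\E(1-|b|^2)^{3/2}$.
\end{Lem}
\begin{proof}
If $v\neq\pm v'$ then $\gamma_v$ and $\gamma_{v'}$ cross transversally
at two points. Otherwise a disc bounded by one of them would lie
properly inside a disc bounded by the other, although both discs have
the same area.

Fix $v'$. Let $r$ be the signed round distance to $\gamma_{v'}$, and let
$\tau$ be a unit vector field tangent to the level sets of $r$. We apply
\eqref{E:dens} to
$F=(2\delta)^{-1}\mathbf 1_{\{|r|<\delta\}}|n\cdot\tau|$.
By the co-area formula $\int_{\gamma_v}F\,ds_0$ is the average, over
$|t|<\delta$, of the number of points of $\gamma_v\cap\{r=t\}$. It is at
most $2$, and tends to $2$ as $\delta\to0$ when $v\neq\pm v'$. So in the
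limit
$$2W=\frac12\int_{\gamma_{v'}}\int f(x,n)\,|\sin\angle(n,n')|\,dn\,ds_0.$$
Here $n'$ is the normal of $\gamma_{v'}$ and $dn$ has total mass $1$. We
average over $v'$ with the weight $\omega$ and use \eqref{E:dens} again:
$$W^2=\int\!\!\int\!\!\int f(x,n)f(x,n')\,\frac\pi2|\sin\angle(n,n')|
\,dn\,dn'\,d\sigma(x).$$
Now $\frac\pi2|\sin t|=1-\sum_{j\neq0}e^{2ijt}/(4j^2-1)$. By Parseval's
identity, the integral over $n,n'$ is at least
$D^2-\frac13(\int f^2dn-D^2)$. The lemma follows from \eqref{E:mom}.
\end{proof}

\begin{Lem}\label{L:pinch}
Assume that $\int x\rho^2d\sigma=0$ and $\max\rho^2\leq2\min\rho^2$.
Then $|b|\leq0.22$ and $1-\epsilon\leq W\leq1-0.949\,\epsilon$.
\end{Lem}
\begin{proof}
Let $t$ be the angle between $\theta$ and $b$. By \eqref{E:bary} and the
pinching, $\langle(\cos t-|b|)_-\rangle\leq2\langle(\cos t-|b|)_+\rangle$.
This says that
$$|b|\leq\langle(\cos t-|b|)_+\rangle
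=\frac1\pi\big(\sqrt{1-|b|^2}-|b|\arccos|b|\big).$$
The right side decreases with $|b|$, and is less than $0.217$ for
$|b|=0.22$. So $|b|\leq0.22$.

Let $z=\sin\alpha$. The two sides of $\gamma_v$ have $\sigma$-measures
$(1\pm z)/2$ and equal areas in $S$. Hence $|z|\leq\frac13$, and so
$1/\cos\alpha\leq1+0.55z^2$.

The function $y$ of Lemma \ref{L:balance} equals $wz$, where $w(v)$ is
the average of $\rho^2$ over the band between $\gamma_v$ and the great
circle $v^\perp$. Since $\E(\sgn(v\cdot x)\,v)=x/2$, the center of mass
condition shows that $wz$ is orthogonal to the linear functions. Let
$z_1$ be the orthogonal projection of $z$ to the linear functions, and
let $w_0=\frac32\min\rho^2$. Then $|w-w_0|\leq w_0/3$, so
$$w_0\|z_1\|_2^2=\E\big((w_0-w)zz_1\big)\leq\tfrac13w_0\|z\|_2\|z_1\|_2.$$
Thus $\|z_1\|_2\leq\frac13\|z\|_2$. As $z$ is odd, $z-z_1$ is a sum of
spherical harmonics with eigenvalues at least $12$. Therefore
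$$\epsilon\geq\E|\nabla z|^2\geq12\|z\|_2^2-10\|z_1\|_2^2
\geq\tfrac{98}9\|z\|_2^2.$$
It follows that
$1-\epsilon\leq W\leq1-\epsilon+0.55\|z\|_2^2\leq1-0.949\,\epsilon$.
\end{proof}

\begin{Thm}\label{T:bisect}
Let $S=(\mathbb S^2,\rho^2ds_0^2)$, where $\int x\rho^2=0$ and
$\max\rho^2\leq2\min\rho^2$. If $\rho$ is not constant then some circle
of length less than $\sqrt{\pi A(S)}$ divides $S$ into two discs of
equal area. In particular $h(S)^2A(S)<4\pi$.
\end{Thm}
\begin{proof}
We rescale so that $A(S)=4\pi$. Suppose that $l(\gamma_v)\geq2\pi$ for
all $v$. We will show that $\rho=1$. By \eqref{E:dens} with $F=\rho$,
\begin{equation}\label{E:long}
W\leq\int\rho D\,d\sigma.
\end{equation}

Put $q=D-1$ and $X=W^2-1+2\epsilon$. By Lemma \ref{L:pinch} we have
$\epsilon\leq0.0484$ and $0\leq X\leq0.16\,\epsilon$. Also $q\leq0.22$,
because $f\leq1+|b|$. In our range
$(1-|b|^2)^{3/2}\leq1-\frac32|b|^2+\frac12|b|^4$. So Lemma \ref{L:cross}
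and \eqref{E:mom} give
$$\int q^2d\sigma\leq\tfrac34X+\tfrac14\big(\E(1-|b|^2)^{3/2}-1+2\epsilon\big)
\leq\tfrac34X+0.132\,\epsilon.$$

By \eqref{E:mom} we have $\int\rho^2(1-q/2)\,d\sigma=1$ and
$\int q\,d\sigma=-\epsilon$. We apply the Cauchy--Schwarz inequality to
\eqref{E:long}:
\begin{align*}
W^2\leq\int\frac{D^2}{1-q/2}\,d\sigma
&=\int\Big(1+\frac52q+\frac94\cdot\frac{q^2}{1-q/2}\Big)d\sigma\\
&\leq1-\frac52\epsilon+2.53\int q^2d\sigma.
\end{align*}
Combining the last two estimates we get
$X+\frac12\epsilon\leq1.9X+0.334\,\epsilon$. Hence
$0.166\,\epsilon\leq0.9X\leq0.144\,\epsilon$, so $\epsilon=0$.

The odd function $\alpha$ is then constant, so $\alpha=0$ and $D=W=1$.
Now \eqref{E:long} says that $\int\rho\,d\sigma\geq1=\int\rho^2d\sigma$,
which forces $\rho=1$.
\end{proof}

\section{Surfaces of large genus}

In this section $S$ has genus $g\geq2$ and area $A$. We write its metric
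as $\rho^2$ times a hyperbolic metric. The hyperbolic area is denoted by
$A_0$, so $A_0(S)=4\pi(g-1)$. Distances, balls and gradients refer to
the hyperbolic metric. With this convention the right side of
\eqref{E:poincare} is $\int|\nabla u|\rho\,dA_0$.

Let $\mu=\rho^2A_0/A$ be the normalized area of $S$, and let
$$M(r)=\max_{x\in S}\mu(B(x,r)).$$
This function is continuous, and $M(0)=0$. The letter $C$ denotes
universal constants.

\begin{Lem}\label{L:conc}
For all $r\geq1$ we have $M(r)\leq Ce^r/(h^2A)$.
\end{Lem}
\begin{proof}
Choose $N$ so that for $t\leq1$ every ball of radius $2t$ in the
hyperbolic plane is covered by $N$ balls of radius $t$. The same then
holds in $S$. Let $p=M(1)/(2N)$. Choose $t\leq1$ and $x$ with
$\mu(B(x,t))=M(t)=p$. Then $\mu(B(x,2t))\leq Np\leq\frac12$.

Let $u\geq0$ be a $\frac1t$-Lipschitz function that equals $1$ on
$B(x,t)$ and vanishes outside $B(x,2t)$. Then $0$ is a median of $u$.
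Since $A_0(B(x,2t))\leq18t^2$, inequality \eqref{E:poincare} gives
$$hpA\leq\frac1t\int_{B(x,2t)}\rho\,dA_0\leq\sqrt{18NpA}.$$
So $M(1)\leq36N^2/(h^2A)$. Finally, a ball of radius $r$ is covered by
$Ce^r$ balls of radius $1$.
\end{proof}

The next lemma needs no bound on the injectivity radius.

\begin{Lem}\label{L:partition}
Let $R>1$ and $\lambda=\frac14+10/(R-1)^2$. There are Lipschitz
functions $F_1,\dots,F_n$ on $S$, with supports of diameter at most
$2R+1$, such that $\sum F_i^2=1$ and $\sum|\nabla F_i|^2\leq\lambda$
almost everywhere.
\end{Lem}
\begin{proof}
Let $\psi$ be a smooth function supported in $(1,R)$ with
$\int\psi^2=\frac1{2\pi}$ and
$\int\psi'^2\leq10(R-1)^{-2}\int\psi^2$. It exists because $\pi^2<10$.
Put $f=\psi/\sqrt{\sinh r}$. Then $2\pi\int f^2\sinh r\,dr=1$, and an
integration by parts gives
$$2\pi\int f'^2\sinh r\,dr=2\pi\int\Big(\psi'^2+\frac{\psi^2}4
-\frac{\psi^2}{4\sinh^2r}\Big)dr\leq\lambda.$$

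Partition $S$ into Borel sets $B_1,\dots,B_n$ of diameter at most $1$.
Let $\tilde B_i$ be the full preimage of $B_i$ in the hyperbolic plane.
For $x\in S$ with lift $\tilde x$ define
$$F_i(x)=\Big(\int_{\tilde B_i}f(d(\tilde x,z))^2\,dA_0(z)\Big)^{1/2}.$$
This does not depend on the lift. It is Lipschitz by the triangle
inequality in $L^2$, and it vanishes when $d(x,B_i)>R$. The sets
$\tilde B_i$ partition the plane, so $\sum F_i^2=1$.

Where $F_i>0$, the Cauchy--Schwarz inequality gives
$$|\nabla F_i(x)|^2\leq\int_{\tilde B_i}f'(d(\tilde x,z))^2\,dA_0(z).$$
Where $F_i=0$, its gradient vanishes almost everywhere. Summing over $i$
finishes the proof.
\end{proof}

\begin{Thm}\label{T:genus}
There is a constant $C$ such that every closed orientable riemannian
surface of genus $g\geq2$ satisfies
$$h(S)^2A(S)\leq\frac\pi2\Big(1+\frac C{\log^2g}\Big)g.$$
In particular hyperbolic surfaces satisfy $h(S)\leq1/\sqrt8+o(1)$ as
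$g\to\infty$.
\end{Thm}
\begin{proof}
By Theorem \ref{T:round} we may assume that $g$ is large. We may also
assume that $h^2A\geq g$. Take $R=1+\frac14\log g$ in Lemma
\ref{L:partition}. By Lemma \ref{L:conc},
$$p:=M(2R+1)\leq C/\sqrt g.$$

Let $\xi_1,\dots,\xi_n$ be independent standard Gaussian variables, and
let $u=\sum\xi_iF_i$. In this proof $\E$ denotes expectation. For each
$x$ the variable $u(x)$ is a standard Gaussian. Since
$\sum F_i\nabla F_i=0$, it is independent of $\nabla u(x)$ for almost
every $x$.

For a unit tangent vector $e$ at $x$ let $s(e)^2$ be the variance of
$\nabla u\cdot e$. Its average over $e$ is at most $\lambda/2$. The
length of a plane vector $Z$ is $\frac\pi2$ times the average of
$|Z\cdot e|$, and $\E|\nabla u\cdot e|=\sqrt{2/\pi}\,s(e)$. Hence
$$\E|\nabla u(x)|\leq\tfrac12\sqrt{\pi\lambda}.$$

Let $\Phi:\mathbb R\to[-1,1]$ be smooth, odd and non-decreasing, with
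$\Phi=1$ on $[\delta,\infty)$. Put $w=\Phi(u)$. We have
$\E\,\Phi'(u(x))\leq2/\sqrt{2\pi}$, so by independence
$\E|\nabla w(x)|\leq\sqrt{\lambda/2}$. Therefore
\begin{equation}\label{E:grad}
\E\int|\nabla w|\rho\,dA_0\leq\sqrt{\lambda/2}\int\rho\,dA_0
\leq\sqrt{2\pi\lambda(g-1)A}.
\end{equation}

If $d(x,x')>2R+1$ then $w(x)$ and $w(x')$ are independent, with mean
zero. So $\bar w=\int w\,d\mu$ satisfies $\E\,\bar w^2\leq p$. If
$c\in[-1,1]$ is a median of $w$, then
$$\int|w-c|\,d\mu\geq\int w(w-c)\,d\mu\geq\int w^2d\mu-|\bar w|.$$
Also $\E\int w^2d\mu\to1$ as $\delta\to0$. From \eqref{E:poincare} and
\eqref{E:grad} we conclude that
$$hA(1-\sqrt p)\leq\sqrt{2\pi\lambda(g-1)A}.$$
Since $\lambda=\frac14+160/\log^2g$, this is the required inequality.
For a hyperbolic surface we substitute $A=4\pi(g-1)$.
\end{proof}

For the lower bound we adapt Ledoux's proof \cite{Le} of Buser's
inequality, using the geodesic flow in place of the heat flow.

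\begin{Prop}\label{P:lower}
For all large $g$ there is a closed hyperbolic surface of genus $g$ with
$h\geq k\geq0.21$.
\end{Prop}
\begin{proof}
There are closed hyperbolic surfaces $S_g$, one in each genus $g\geq2$,
with $\liminf\lambda_1(S_g)\geq\frac14$. This was proved along a
sequence of genera by Hide and Magee \cite{HM}, and in general by
Anantharaman and Monk; see \cite[Theorem 1.1]{HMT}.

The operator that averages over circles of radius $4$ multiplies an
eigenfunction with eigenvalue $s(1-s)$, $\operatorname{Re}s\geq\frac12$,
by
$$\varphi_s=\frac1\pi\int_0^\pi(\cosh4+\sinh4\cos t)^{-s}dt.$$
We have $|\varphi_s|\leq\varphi_{\operatorname{Re}s}$. By Gauss's
formula $1/\varphi_{1/2}$ is the arithmetic-geometric mean of $e^2$ and
$e^{-2}$, which exceeds $2.154$. So for large $g$ this operator has norm
at most $0.465$ on the functions of mean zero on $S_g$.

Let $\Omega\subset S_g$ have area $tA$. Consider a random geodesic
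segment of length $4$, with uniformly distributed initial vector. By the
norm bound, exactly one of its endpoints lies in $\Omega$ with
probability at least $2t(1-t)\cdot0.535$. By Crofton's formula, its
expected number of crossings with $\bd\Omega$ is $8\,l(\bd\Omega)/(\pi A)$.
Hence $k\geq0.535\,\pi/8>0.21$.
\end{proof}

\section{Isoperimetric profiles}

An annulus in $\mathbb C$ is a set $P=\{r_1\leq|z-z_0|<r_2\}$ with
$0\leq r_1<r_2$, and its double is $2P=\{r_1/2\leq|z-z_0|<2r_2\}$. We
use the following theorem of Grigor'yan, Netrusov and Yau
\cite[Theorem 1.1]{GNY}. There is $c>0$ such that, for every finite
non-atomic measure $\nu\neq0$ on $\mathbb C$ and every $m\geq1$, there
are $m$ annuli with pairwise disjoint doubles, each of measure at least
$2c\,\nu(\mathbb C)/m$.

\begin{Thm}\label{T:gap}
For every $\beta>4\pi$ there is $\Lambda$ with the following property.
Let $S$ be an orientable riemannian surface without boundary, of finite
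genus and infinite area, not necessarily complete. Assume that for some
$K>0$ we have $I_S(t)^2\geq\beta t$ for all $t\in[K,\Lambda K]$. Then
$\liminf_{t\to\infty}I_S(t)/t>0$.
\end{Thm}
\begin{proof}
Fix $\gamma$ with $2<\gamma<\beta/2\pi$, and an integer $N$ with
$e^N>9/c$. Let $n$ be a large number, to be chosen in terms of $\gamma$
only. Set $\Lambda=n^\gamma$ and $T=\Lambda K/3$.

Suppose that the conclusion fails. Then there are compact regions
$\Omega$ of arbitrarily large area with $l(\bd\Omega)/A(\Omega)$
arbitrarily small. Removing a fixed compact subsurface that carries all
the genus adds a bounded amount to the perimeter and removes a bounded
amount of area. So we may assume that $\Omega$ has a planar
neighbourhood. By Koebe's uniformization theorem, applied to each
component, we may regard $\Omega$ as a subset of $\mathbb C$ with a
metric $\rho^2|dz|^2$. Let $\nu$ be the area measure of $\Omega$.

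Take $m=\lceil A(\Omega)/T\rceil$, so that $T/2\leq A(\Omega)/m\leq T$.
Since the doubles of the $m$ annuli are disjoint, one of them, $P$,
satisfies
$$\nu(P)\geq cT,\qquad\nu(2P)\leq3T,\qquad
l(\bd\Omega\cap2P)\leq3T\,\frac{l(\bd\Omega)}{A(\Omega)}.$$
We choose $\Omega$ so that the last quantity is at most
$(\sqrt\beta-\sqrt{2\pi\gamma})\sqrt K$.

Let $V\subset2P$ be a closed round disc or round annulus whose boundary
is transversal to $\bd\Omega$, with $\nu(V)\geq K$. Then
$\nu(V)\in[K,\Lambda K]$, and the hypothesis applied to $V\cap\Omega$
gives
$$l(\bd V\cap\Omega)^2\geq2\pi\gamma\,\nu(V).$$
Now let such a set $V_s$ expand inside $2P$, so that the logarithms of
the radii of its $j\in\{1,2\}$ boundary circles change with unit speed.
By the Cauchy--Schwarz inequality,
$\frac d{ds}\nu(V_s)\geq l(\bd V_s\cap\Omega)^2/(2\pi j)$ for almost
every $s$. Hence
\begin{equation}\label{E:growth}
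\nu(V_s)\geq e^{\gamma s/j}\,\nu(V_0)\qquad\text{if }\nu(V_0)\geq K.
\end{equation}

We apply this first to discs. Let $z_0$ be the center of $P$, and
consider a shell
$$Q=P\cap\{r\leq|z-z_0|\leq er\}.$$
For $x\in Q$ the open disc of center $x$ and radius $r/2$ lies in $2P$.
By \eqref{E:growth}, the disc of center $x$ and radius $r/2n$ has
measure at most $3Tn^{-\gamma}=K$. The shell is covered by $Cn^2$ such
discs, with $C$ universal. So
$$\nu(Q)\leq Cn^2K=3Cn^{2-\gamma}\,T.$$
As $\gamma>2$, we can choose $n$ so that $3Cn^{2-\gamma}\leq c/4N$ and
$n^\gamma\geq9/c$.

We apply \eqref{E:growth} next to annuli. Divide $P$ by two concentric
circles into three parts of equal measure, and let $V_0$ be the closure
of the middle part. Then $\nu(V_0)\geq cT/3\geq K$. Any $N$ shells have
total measure at most $cT/4$, so neither of the other two parts is
covered by $N$ shells. Thus $V_0$ can expand for time $N$ inside $P$.
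This gives
$$3T\geq\nu(V_N)\geq e^N\,cT/3>3T,$$
which is a contradiction.
\end{proof}

\begin{Rem}
The proof is effective. For $4\pi<\beta\leq8\pi$ one can take
$\Lambda=\exp(C/(\beta-4\pi))$, with $C$ universal.
\end{Rem}

\end{document}
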